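\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[The Krzy\.z problem for annuli]{Solution of the Krzy\.z problem for annuli}
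\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Krzy\.z conjecture, recently proved by T.~Zhang, says that the Taylor
coefficients of positive order of a holomorphic map from the unit disk into
the punctured disk have modulus at most $2/e$. We solve the corresponding
problem for every annulus and every coefficient. If $e^{-h}<|f|<1$ and
$\cot\alpha=h/\pi$, the sharp bound is $2e^{-\alpha\cot\alpha}\cos\alpha$,
and we find all extremal functions. The Krzy\.z inequality is the limiting
case $h\to\infty$. Our proof uses neither that inequality nor the
Agler--McCarthy entropy inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Krzy\.z conjecture}
We write $\D$ for the open unit disk, $\T$ for its boundary, and
$\widehat f(k)$ for the $k$-th Taylor coefficient at the origin of a function
$f$ holomorphic in $\D$. For a bounded domain $\Omega\subset\C$ and $n\ge1$,
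put
\[
K_n(\Omega)=\sup\{|\widehat f(n)|:\ f\colon\D\to\Omega\text{ is holomorphic}\}.
\]
By the Schwarz lemma, $K_1(\Omega)$ is the supremum of $|F'(0)|$ over the
universal covering maps $F\colon\D\to\Omega$. The functions $F(\zeta^n)$ show
that $K_n(\Omega)\ge K_1(\Omega)$. Rogosinski \cite{Rog43} proved equality for
convex $\Omega$, by averaging $f$ over the $n$-th roots of unity. If $\Omega$
is not convex, the average may leave $\Omega$. Krzy\.z \cite{Krz68} conjectured
in 1968 that equality nevertheless holds for the punctured disk. This is now a
theorem.

\begin{thm}[Zhang \cite{Zha26}]\label{thm:Krzyz}
For every $n\ge1$ one has $K_n(\D\setminus\{0\})=2/e$.
\end{thm}

For a long time the conjecture was attacked one coefficient at a time. The
case $n=3$ is due to Hummel, Scheinberg and Zalcman \cite{HSZ77}, the case
$n=4$ to Tan \cite{Tan83} and Brown \cite{Bro87}, and the case $n=5$ to Samaris
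\cite{Sam03}. Wikstr\"om \cite{Wik26} and Xie \cite{Xie26} treated $n=6$ and
$n=7$. See \cite{MSUV15} for more of the history.

An extremal function is a singular inner function with at most $n$ atoms
\cite{HSZ77}. Agler and McCarthy \cite{AM21} reduced the case of exactly $n$
atoms to an entropy inequality for polynomials, which Lei and Zhang
\cite{LZ26} proved. Zhang \cite{Zha26} then excluded extremal functions with
fewer atoms. His paper also reports a different proof announced by Mira.

\subsection{The problem for annuli}
Up to scaling, a bounded domain invariant under all rotations about the origin
is the disk, the punctured disk, or one of the annuli
\[
\A_h=\{w\in\C:\ e^{-h}<|w|<1\},\qquad 0<h<\infty .
\]
Krushkal \cite[\S10.4]{Kru25} proposed the coefficient problem for ring
domains as an extension of the Krzy\.z conjecture, and pointed out that it is
open even for $\A_h$.

\begin{prob}\label{prob:annulus}
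Determine $K_n(\A_h)$ for all $n\ge1$ and $h>0$, and find the extremal
functions.
\end{prob}

This problem contains the Krzy\.z problem. Indeed, if $f$ maps $\D$ into
$\D\setminus\{0\}$ and $0<s<1$, then $f(s\zeta)$ takes its values in some
$\A_h$. Therefore
\begin{equation}\label{eq:limit}
K_n(\D\setminus\{0\})=\lim_{h\to\infty}K_n(\A_h).
\end{equation}

\subsection{Main result}
We solve Problem~\ref{prob:annulus} completely. Given $h>0$, define $\kappa$,
$\alpha\in(0,\pi/2)$, $c_0$ and $c_1$ by
\[
\kappa=\cot\alpha=\frac h\pi,\qquad
c_0=e^{-\kappa\alpha},\qquad c_1=2c_0\cos\alpha .
\]
The function
\begin{equation}\label{eq:F}
F(\zeta)=c_0\left(\frac{1+e^{i\alpha}\zeta}{1+e^{-i\alpha}\zeta}\right)^{-i\kappa}
=c_0+c_1\zeta+\cdots
\end{equation}
is a universal covering map of $\A_h$. Its modulus is $e^{-h}$ on the arc
$\{e^{i\theta}:|\theta-\pi|<\alpha\}$ and $1$ on the complementary arc.

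\begin{thm}\label{thm:main}
Let $h>0$ and let $f\colon\D\to\A_h$ be holomorphic. Then, for every $n\ge1$,
\begin{equation}\label{eq:main}
|\widehat f(n)|\le 2e^{-\alpha\cot\alpha}\cos\alpha .
\end{equation}
Equality holds for a given $n$ exactly when
$f(\zeta)=\eta_1F(\eta_2\zeta^n)$ with $|\eta_1|=|\eta_2|=1$. In particular,
$K_n(\A_h)=K_1(\A_h)$.
\end{thm}

As $h\to\infty$, the bound is $\frac2e\bigl(1-\frac{\pi^2}{6h^2}+O(h^{-4})\bigr)$.
By \eqref{eq:limit} we obtain a new proof of Theorem~\ref{thm:Krzyz}, and
$K_n(\Omega)=K_1(\Omega)$ for every bounded rotation invariant domain $\Omega$.

Theorem~\ref{thm:main} also shows that, when $|f(0)|\ge c_0$, the
Schwarz--Pick bound for $f'(0)$ holds for every coefficient.

\begin{cor}\label{cor:fixed}
Let $f\colon\D\to\A_h$ be holomorphic, and suppose that $|f(0)|=e^{-t}$ with
$t\le\alpha\cot\alpha$. Then, for every $n\ge1$,
\[
|\widehat f(n)|\le\frac{2h}{\pi}\,e^{-t}\sin\frac{\pi t}{h}.
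\]
Equality holds exactly when $f(\zeta)=f_1(\zeta^n)$ for a universal covering
map $f_1$ of $\A_h$.
\end{cor}

The proof takes place on the Riemann surface of
\[
Q(z)=z+i\log f(e^{iz/n}),\qquad \im z>0 .
\]
For a suitable extremal function $f$, this surface is the upper half-plane with
horizontal strips of height $h$ attached along disjoint intervals $I$, which we
call \emph{gates}. The coefficient $\widehat f(n)$ is the mean of
$\re e^{-iQ}$ over the boundary. We cut the corresponding harmonic function
for $F$ along its vertical lines of symmetry and move the pieces to the surface
of $f$. Inside a long gate the pieces do not meet, and we fill the space between
them with a function $v(\im q)+e^{-2h}\re e^{iq}$. Green's formula gives a
decomposition
\begin{equation}\label{eq:split}
2\pi n\bigl(c_1-\widehat f(n)\bigr)
=\mathcal D+\sum_I\int_{-h}^\infty v'(\tau)W_I(\tau)\,d\tau+\sum_I\E_I .
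\end{equation}
The boundary term $\mathcal D$ is non-negative by construction. We prove that
$v'$, the fluxes $W_I$ and the endpoint terms $\E_I$ are non-negative too. The
last two estimates depend on a consequence of extremality: the ends of every
gate lie within $\pi/2$ of $2\pi\Z$.

Three ingredients come from Zhang's paper \cite{Zha26}. They are the function
$Q$ together with the second variation in Proposition~\ref{prop:regular}, the
level curve in Lemma~\ref{lem:surface}, and the idea of comparing with the
extremal function for $n=1$. A curve of the same kind occurs in Biane's work on
free convolution \cite{Bia97}. Zhang's comparison rests on numerical bounds for
the harmonic extensions of one particular periodic function to slit planes. The
new steps here are the localization of the gates, the comparison function
behind \eqref{eq:split}, and the flux and endpoint estimates. They work for all
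$h$ at once. Rotational symmetry is essential to the method, and we do not
treat other ring domains.

\subsection*{Organization of the paper}
Section~\ref{s:2} selects an extremal function for which $Q$ is locally
univalent. Section~\ref{s:3} describes its surface and locates the gates.
Section~\ref{s:4} collects the properties of the covering map $F$.
Sections~\ref{s:5} and~\ref{s:6} treat the flux term and the endpoint term. In
Section~\ref{s:7} we derive \eqref{eq:split} and deduce
Theorem~\ref{thm:main} and Corollary~\ref{cor:fixed}.

\section{Regular extremal functions}\label{s:2}

Fix $h>0$ and $n\ge1$. Let $\B=\B_h$ be the compact family of holomorphic
functions on $\D$ with $e^{-h}\le|f|\le1$. We call $f\in\B$ \emph{extremal} if
it maximizes $\re\widehat f(n)$. The family $\B$ contains $F(\zeta^n)$ and is
invariant under multiplication by unimodular constants. So $\widehat f(n)$ is
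real and at least $c_1$ for every extremal $f$.

Let $\HH$ be the upper half-plane, and write $z=x+iy$ and $\zeta=e^{iz/n}$.
The mean over $\R$ of a $2\pi n$-periodic function is denoted by $\mean{\cdot}$.
For $f\in\B$, put
\[
u(x)=\log|f(e^{ix/n})|,\qquad t(f)=-\log|f(0)|=-\mean u .
\]
The function $f$ is outer, so it is determined by $u$ and $\arg f(0)$. Every
measurable $2\pi n$-periodic function with values in $[-h,0]$ occurs as $u$;
we call such functions \emph{admissible}. Define
\begin{gather*}
Q(z)=z+i\log f(\zeta),\qquad
P(z)=\sum_{k=1}^n\widehat f(n-k)\zeta^{-k},\\
P^*(z)=\overline{P(\bar z)},\qquad T=P+\re\widehat f(n)+P^* .
\end{gather*}
Then $Q(z+2\pi n)=Q(z)+2\pi n$ and $e^{-iQ}=\zeta^{-n}f(\zeta)$, so
\begin{equation}\label{eq:coefficient}
\widehat f(n)=\mean{e^{-iQ(\,\cdot\,+iy)}},\qquad y\ge0 .
\end{equation}
The trigonometric polynomial $T$ is real on $\R$. It is non-constant because
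$f(0)\ne0$. If $u$ is replaced by $u+sw$, with $w$ bounded and $\arg f(0)$
fixed, the Herglotz formula for $\log f$ gives
\begin{equation}\label{eq:first-variation}
\frac{d}{ds}\Big|_{s=0}\re\widehat f(n)=\mean{Tw}.
\end{equation}

A set $E\subset\R$ is \emph{elementary} if, for some $N\ge1$,
\[
E=\bigcup_{j=1}^N[x_{2j-1},x_{2j}]+2\pi n\Z,
\qquad x_1<\dots<x_{2N}<x_1+2\pi n .
\]
If $u=-h\one_E$ with $E$ elementary, the Poisson formula gives, for $z\in\HH$,
\begin{equation}\label{eq:Q-integral}
\im Q(z)=y\left(1-\kappa\int_E\frac{ds}{|z-s|^2}\right),\qquad
Q'(z)=1-\kappa\int_E\frac{ds}{(z-s)^2}.
\end{equation}
Equivalently,
\begin{equation}\label{eq:Q-sum}
Q(z)=z+\gamma+\kappa\sum_{j=1}^{2N}(-1)^{j-1}\log\sin\frac{z-x_j}{2n},
\end{equation}
where $\gamma\in\R$ and the branches make the sum real on $\R\setminus E$.
Thus $Q'$ is a rational function of $\zeta$ of degree $2N$. It is real on $\T$,
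has simple poles at the points $e^{ix_j/n}$, and equals $1$ at $0$ and $\infty$.

\begin{defin}\label{def:regular}
A function $f\in\B$ with $\widehat f(n)>0$ is \emph{regular} if
\begin{enumerate}[label=(\roman*)]
\item $u=-h\one_E$ for an elementary set $E$, with $T\le0$ on $E$ and $T\ge0$
on $\R\setminus E$;
\item $Q'$ has no zeros in $\HH$.
\end{enumerate}
\end{defin}

\begin{lem}\label{lem:first-order}
If $f$ is extremal, then $u$ is the unique maximizer of $\mean{Tw}$ among
admissible $w$, and $f$ satisfies Definition~\ref{def:regular}\textup{(i)}.
\end{lem}

\begin{proof}
Apply \eqref{eq:first-variation} to $u+s(w-u)$, $0\le s\le1$. This gives
$\mean{Tw}\le\mean{Tu}$ for every admissible $w$. Since $T$ has finitely many
zeros in a period, the only maximizer, up to null sets, is $-h\one_E$, where $E$
is the closure of $\{T<0\}$. As $f$ is non-constant, $E$ is neither empty nor
all of $\R$. Hence $E$ is elementary.
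\end{proof}

The next proof carries the variation of \cite[Lemma~1.9]{Zha26} over from atoms
to intervals. Put $t_0=\kappa\alpha=t(F)$.

\begin{prop}\label{prop:regular}
There is a regular extremal function $f$ such that
$|t(g)-t_0|\le|t(f)-t_0|$ for every extremal function $g$.
\end{prop}

\begin{proof}
For $0<\varepsilon<c_1/h^2$, let $f_\varepsilon$ maximize
\begin{equation}\label{eq:perturbed}
\re\widehat f(n)+\varepsilon\bigl(t(f)-t_0\bigr)^2
\end{equation}
over $\B$. It is non-constant, since $0\le t\le h$ on $\B$. The proof of
Lemma~\ref{lem:first-order}, with $T-2\varepsilon(t(f_\varepsilon)-t_0)$ in
place of $T$, shows that the function $Q$ of $f_\varepsilon$ has the form
\eqref{eq:Q-sum}.

Suppose that $Q'(z_0)=0$ for some $z_0\in\HH$. With $\zeta_0=e^{iz_0/n}$, put
\[
\beta=\frac{\zeta-\zeta_0}{1-\bar\zeta_0\zeta},\qquad
b_1=\frac{\beta+\beta^{-1}}2,\qquad b_2=\frac{\beta-\beta^{-1}}{2i}.
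\]
These are functions of $z$. Both $b_1$ and $b_2$ are real on $\R$, and
$b_1^2+b_2^2=1$. For $\nu=1,2$ and small real $s$, replace $x_j$ by
$x_j-sb_\nu(x_j)$ and $\gamma$ by $\gamma+s\gamma_\nu$ in \eqref{eq:Q-sum},
where $\gamma_\nu\in\R$. This is a variation within $\B$. Let a dot denote
$d/ds$ at $s=0$.

The zeros of $Q'$ at $\zeta_0$ and $1/\bar\zeta_0$ cancel the poles of $b_\nu$.
Hence $\dot Q_\nu$ and $Q'b_\nu$ are rational functions of $\zeta$ with the same
principal parts, and both are real on $\T$. We choose $\gamma_\nu$ so that
$\dot Q_\nu=Q'b_\nu$. Differentiating \eqref{eq:Q-sum} twice, we also get
$\ddot Q_1+\ddot Q_2=Q''$. The two second variations of $e^{-iQ}$ therefore add
up to
\[
\bigl(-iQ''-(Q')^2\bigr)e^{-iQ}=\bigl(e^{-iQ}\bigr)'' .
\]
This has mean zero on the line $y=1$. By \eqref{eq:coefficient}, the two second
variations of $\widehat f(n)$ add up to zero.

The quantity $t$ is affine in $s$. Since $t=-\lim_{y\to\infty}\im(Q(z)-z)$, we
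have $\dot t_\nu=-\im b_\nu|_{\zeta=0}$. At $\zeta=0$ we have $|\beta|\ne1$, so
$b_1$ and $b_2$ are not both real there. Thus the two second variations of
\eqref{eq:perturbed} add up to $2\varepsilon(\dot t_1^{\,2}+\dot t_2^{\,2})>0$,
which is impossible at a maximum. We conclude that
$Q'=1-\zeta f_\varepsilon'(\zeta)/(nf_\varepsilon(\zeta))$ has no zeros for
$\zeta\in\D$.

Let $f$ be a limit point of $f_\varepsilon$ as $\varepsilon\to0$. Then $f$ is
extremal. It is regular by Lemma~\ref{lem:first-order} and Hurwitz's theorem.
If $g$ is extremal, comparing the values of \eqref{eq:perturbed} at $g$ and
$f_\varepsilon$ gives $|t(g)-t_0|\le|t(f_\varepsilon)-t_0|$. This inequality
passes to the limit.
\end{proof}

\section{The surface and its gates}\label{s:3}

In this section $f$ is any regular function. We write $q=\sigma+i\tau$ for the
variable in the image of $Q$, and put
\[
\Sigma=\{q:-h<\tau<0\},\qquad L(q)=\re e^{-iq}=e^\tau\cos\sigma .
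\]

All $2N$ zeros of $Q'$ in a period are real. Since $\int_\R(z-s)^{-2}ds=0$ for
$z\in\HH$, we have
\[
Q'(x)=1+\kappa\int_{\R\setminus E}\frac{ds}{(x-s)^2}>0
\]
in the interior of $E$. On each component of $\R\setminus E$ we have $Q'''<0$,
and $Q'\to-\infty$ at both ends. Such a component contains at most two zeros of
$Q'$, counted with multiplicity, and hence exactly two. Its intersection with
$\{Q'\ge0\}$ is a compact interval, possibly a point, which we call a
\emph{flat}. The open interval between two consecutive flats is called a
\emph{base}. Each base contains exactly one component of $E$.

\begin{lem}\label{lem:surface}
There is a continuous $2\pi n$-periodic function $Y$, zero on the flats and
positive on the bases, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Q$ maps $\{y>Y(x)\}$ conformally onto $\HH$, and the graph of $Y$
increasingly onto $\R$. The part of the graph over a base $B$ is mapped onto a
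bounded open interval $I$, called a \emph{gate}.
\item $Q$ maps $\{x\in B,\ 0<y<Y(x)\}$ conformally onto $\Sigma$. The line
$\tau=-h$ corresponds to the interior of $B\cap E$, and $\R\setminus I$
corresponds to $\overline B\setminus E$.
\item The inverse maps $\omega$ on $\HH$ and $\omega_I$ on $\Sigma$ continue
each other analytically across $I$, and $\re\omega'>0$ on $\HH\cup I$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $x$, the quantity $\kappa\int_E|z-s|^{-2}ds$ decreases strictly to $0$
as $y$ increases. Its limit as $y\downarrow0$ is $+\infty$ on $E$ and $1-Q'(x)$
off $E$. This limit exceeds $1$ exactly on the bases. There we let $Y(x)$ be the
height at which the quantity equals $1$, and elsewhere we put $Y=0$. By
\eqref{eq:Q-integral}, $\im Q$ has the sign of $y-Y(x)$ in $\HH$. This also
shows that $Y$ is continuous.

If $z\in\HH$ and $y\ge Y(x)$, then \eqref{eq:Q-integral} gives
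$|Q'(z)-1|<1$, so $\re Q'(z)>0$. Hence $Y$ is real analytic on each base. There
the real function $\chi(x)=Q(x+iY(x))$ satisfies $\chi'/Q'=1+iY'$. Taking real
parts, we see that $\chi'>0$. On the flats $\chi=Q$ is increasing too, so $\chi$
is an increasing homeomorphism of $\R$. Since $Q(z)-z$ is bounded on
$\{y\ge Y(x)\}$, the map $Q\colon\{y>Y(x)\}\to\HH$ is proper. It is injective on
the boundary, so it has degree one. This proves (i).

Let $B=(x_-,x_+)$, $B\cap E=[a,b]$ and $I=(l,r)$. Since
$\im Q=y+\log|f|>-h$, the region in (ii) is mapped into $\Sigma$. On $(x_-,a)$
the function $Q$ decreases from $l$ to $-\infty$. On $(a,b)$ it traverses the
line $\tau=-h$ from left to right. On $(b,x_+)$ it decreases from $+\infty$ to
$r$. So the map is again proper and injective on the boundary, which proves
(ii). Part (iii) follows from $\re Q'>0$.
\end{proof}

The maps $\omega$ and $\omega_I$ are continuous up to the boundary. The zeros
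of $Q'$ have order at most two, so $\omega'$ and $\omega_I'$ are
$O(|q-q_0|^{-2/3})$ near an end $q_0$ of a gate. By \eqref{eq:Q-sum}, as
$\sigma\to\pm\infty$, the map $\omega_I$ tends to an endpoint of $B\cap E$ and
$\omega_I'$ tends to zero, both at the rate $O(e^{-|\sigma|/\kappa})$.

From now on we regard $x$ and $y$ as functions of $q$, by means of $\omega$ on
$\HH$ and by means of $\omega_I$ on the strip attached along $I$. Thus $y$ is
harmonic, and $\partial_\tau y=\partial_\sigma x>0$ on $\HH$ and on the gates.

\begin{lem}\label{lem:Z}
The harmonic function $Z=\re(P^*-P)$ vanishes on $\R$. The function
$Z+L\circ Q$ is bounded in $\HH$ and tends to $\widehat f(n)$ as $y\to\infty$.
In the coordinate $q=Q(z)$,
\begin{equation}\label{eq:grad-Z}
\partial_\sigma Z=-\im T,\qquad \partial_\tau Z=-\re T .
\end{equation}
\end{lem}

\begin{proof}
The first assertion is clear. The second holds because
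$e^{-iQ}-P-\widehat f(n)$ is a bounded holomorphic function of $\zeta$ which
vanishes at $0$.

By Definition~\ref{def:regular}(i), $T$ vanishes at every $x_j$. So $TQ'$ is a
Laurent polynomial in $\zeta$, real on $\T$. As $\zeta\to0$,
\[
TQ'=e^{-iQ}Q'+O(\zeta)=i\bigl(e^{-iQ}\bigr)'+O(\zeta)=iP'+O(\zeta).
\]
It follows that $TQ'=i(P-P^*)'$. Hence $dZ=-\im(T\,dQ)$, which is
\eqref{eq:grad-Z}.
\end{proof}

Let $U_I$ be the Poisson integral in $\HH$ of $(Z\circ\omega)\one_I$. The
bounded harmonic function $Z\circ\omega+L$ equals $\cos\sigma$ at the real
points outside the gates. So it equals $\sum_IU_I+e^{-\tau}\cos\sigma$, that is,
\begin{equation}\label{eq:Z-top}
Z(\omega(q))=\sum_IU_I(q)-2\sinh\tau\cos\sigma,\qquad q\in\HH .
\end{equation}

\begin{prop}\label{prop:location}
If $\sigma\in\R$ belongs to no gate, then $\cos\sigma\ge0$. In particular, both
ends of every gate lie in $[-\pi/2,\pi/2]+2\pi\Z$.
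\end{prop}

\begin{proof}
For a gate $I$, define $Z_I$ on $\overline\HH$ by $Z_I(q)=Z(\omega_I(\bar q))$
for $0\le\tau\le h$, and $Z_I(q)=0$ for $\tau\ge h$. This function is bounded
and continuous, and it is harmonic off the line $\tau=h$. By \eqref{eq:grad-Z},
the jump of $\partial_\tau Z_I$ across that line is $-T$, evaluated at a point
of $E$. The jump is non-negative, so $Z_I$ is subharmonic. It has the same
boundary values as $U_I$, and therefore $Z_I\le U_I$.

Let $\sigma$ belong to no gate. Then $\omega(\sigma)$ and all the points
$\omega_I(\sigma)$ lie in $\R\setminus E$, where $Z=0$ and $T\ge0$. For
$0<\tau<h$, \eqref{eq:Z-top} and \eqref{eq:grad-Z} give
\begin{align*}
2\sinh\tau\cos\sigma
&\ge\sum_IZ_I(\sigma+i\tau)-Z(\omega(\sigma+i\tau))\\
&=\int_0^\tau\re\Bigl(\sum_IT(\omega_I(\sigma-is))+T(\omega(\sigma+is))\Bigr)ds .
\end{align*}
The last series converges uniformly, because $T$ vanishes at the $x_j$ and so
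its terms are $O(e^{-\operatorname{dist}(\sigma,I)/\kappa})$. Divide by $\tau$
and let $\tau\downarrow0$.
\end{proof}

\section{The covering map}\label{s:4}

We now take $n=1$ and $f=F$, with $\log F(0)$ real, and mark the resulting
functions with a subscript $0$. From \eqref{eq:F},
\begin{equation}\label{eq:Q0}
Q_0(z)=z-\frac\kappa2\int_{-\alpha}^{\alpha}\tan\frac{z+s}2\,ds,\qquad
Q_0'(z)=\frac{\cos z}{\cos z+\cos\alpha},
\end{equation}
and
\begin{equation}\label{eq:T0}
T_0=c_1+2c_0\cos z,\qquad T_0Q_0'=2c_0\cos z,\qquad Z_0=-2c_0\sinh y\cos x .
\end{equation}
Here $E=[\pi-\alpha,\pi+\alpha]+2\pi\Z$, so $F$ is regular. Its flats are the
translates of $[-\pi/2,\pi/2]$ by $2\pi\Z$. The map $Q_0$ commutes with
reflection in each vertical line through a multiple of $\pi$. So the gates of
$F$ are
\[
G_j=(2\pi j+R,\ 2\pi(j+1)-R),\qquad j\in\Z,\qquad R=Q_0(\pi/2)>0 .
\]

Let $H$ be the function $Z_0$ in the coordinate $q$ on $\overline\HH$. Let
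$H_j$ be $Z_0$ in the coordinate $q$ on the copy of $\overline\Sigma$ attached
along $G_j$. Then $H$ is even and $2\pi$-periodic in $\sigma$, the function
$H_0$ is symmetric about $\sigma=\pi$, and $H_j(q)=H_0(q-2\pi j)$. By
\eqref{eq:grad-Z}, these functions are $C^1$ up to the boundary. On $\R$, put
\[
\varphi_j=H_j,\qquad \Theta=-\partial_\tau H,\qquad \Theta_j=-\partial_\tau H_j .
\]
By \eqref{eq:T0}, $\varphi_j$ is positive on $G_j$. It vanishes elsewhere, and
$H=\sum_j\varphi_j$ on $\R$. Also $\Theta_j=\Theta$ on $\overline{G_j}$, and
$\Theta_{-1}(\sigma)=\Theta_0(-\sigma)$.

Put
\[
\lambda=\frac{\pi}{2h},\qquad J(s)=\frac{\lambda^2}{\pi\sinh^2\lambda s}.
\]
For a bounded function $\phi$ on $\R$, let $\mathcal P\phi$ be the bounded
harmonic function on $\Sigma$ with boundary values $\phi$ on $\R$ and $0$ on the
line $\tau=-h$. Differentiating the Poisson kernel of the strip gives
\begin{equation}\label{eq:J}
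-\partial_\tau\mathcal P\phi(\sigma)=(J*\phi)(\sigma),
\qquad \sigma\in\R\setminus\operatorname{supp}\phi .
\end{equation}
In particular, $\Theta_j=J*\varphi_j$ off $\overline{G_j}$. On $(0,\infty)$ the
kernel $J$ is positive, decreasing and convex, and $s^2J(s)$ is decreasing.

\begin{lem}\label{lem:model}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\pi/2-1\le R<\pi/2$, and $\varphi_0$ is increasing on $[R,\pi]$.
\item On $[-R,R]$ the function $\Theta$ is concave and at least $c_1$, and
$\Theta(0)>2c_1$. On $(-\infty,R]$ the function $\Theta_0$ is positive and
strictly increasing, with $\Theta_0(R)=c_1$.
\item $\int_{-\infty}^R\Theta_0<2c_0=\int_0^R\Theta$, and $\int_0^p\Theta>c_0$
for $R\le p\le\pi/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma\in(R,\pi)$, and let $z=x+iy$ be the corresponding point of the
graph of $Y$. Then $\pi/2<x<\pi$ and $y>0$. We have
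\[
\tan\frac{z+s}2=\frac{\sin(x+s)+i\sinh y}{\cos(x+s)+\cosh y}.
\]
Comparing the real and imaginary parts of $z-Q_0(z)$ in \eqref{eq:Q0} gives
\begin{equation}\label{eq:shift}
|x-\sigma|\le\frac{y}{\sinh y}<1 .
\end{equation}
Letting $\sigma\downarrow R$, we get $R\ge\pi/2-1$. Also $R<\pi/2$, since
$Q_0'<1$ on $[0,\pi/2]$. By \eqref{eq:grad-Z},
$\varphi_0'(\sigma)=2c_0\sin x\sinh y>0$. This proves (i).

By \eqref{eq:Z-top},
\[
\Theta(\sigma)=2\cos\sigma-\frac1\pi\int_\R\frac{H(s)}{(\sigma-s)^2}\,ds,
\qquad |\sigma|<R,
\]
and the right-hand side is concave. By \eqref{eq:grad-Z},
$\Theta(Q_0(x))=T_0(x)\ge c_1$ for $|x|\le\pi/2$. In particular,
$\Theta(0)=c_1+2c_0>2c_1$ and $\Theta_0(R)=\Theta(R)=c_1$. The rest of (ii)
follows from $\Theta_0=J*\varphi_0$.

For (iii) we use $T_0\,dQ_0=2c_0\,d(\sin z)$. The ray $(-\infty,R]$ on the
boundary of the strip corresponds to $\pi/2\le x<\pi-\alpha$. Hence
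\[
\int_{-\infty}^R\Theta_0=2c_0(1-\sin\alpha),\qquad \int_0^R\Theta=2c_0 .
\]
If $p\in(R,\pi/2]$ corresponds to $x+iy$, then $\pi/2<x<\pi/2+1$ by
\eqref{eq:shift}. So
$\int_0^p\Theta=2c_0\sin x\cosh y>2c_0\cos1>c_0$.
\end{proof}

The next lemma will be used in Section~\ref{s:6}.

\begin{lem}\label{lem:S}
Let $\Xi=J*(\varphi_0\one_{[\pi/2,\infty)})$ on $(-\infty,\pi/2)$. Then
\[
S:=\Theta-\Theta_0-\Theta_{-1}+\Xi>0\qquad\text{on }[0,\pi/2).
\]
\end{lem}

\begin{proof}
On $[R,\pi/2)$ we have $S=\Xi-\Theta_{-1}$, which is increasing. On $[0,R)$,
\[
S=\Theta-J*\bigl(\varphi_{-1}+\varphi_0\one_{(-\infty,\pi/2)}\bigr),
\]
which is concave. Also $S$ is continuous, and $S(0)>0$ by
Lemma~\ref{lem:model}(ii). It remains to show that
\[
S(R)=\int_{\pi/2}^\infty\varphi_0(s)J(s-R)\,ds-\int_\R\varphi_0(s)J(s+R)\,ds>0 .
\]
The superlevel sets of $\varphi_0$ are intervals $(p,2\pi-p)$ with $R\le p<\pi$.
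So it suffices to prove this inequality with $\varphi_0$ replaced by the
indicator of such an interval. For $p\ge\pi/2$ it is clear. For $p<\pi/2$ it
reads
\begin{equation}\label{eq:two-intervals}
\int_{\pi/2-R}^{p+R}J(s)\,ds>\int_{2\pi-p-R}^{2\pi-p+R}J(s)\,ds .
\end{equation}
Here $\pi/2-R\le1<p+R<\pi<2\pi-p-R$. Since $s^2J(s)$ is decreasing, it is enough
to verify \eqref{eq:two-intervals} with $s^{-2}$ in place of $J(s)$. The
difference of the two sides is then
\[
\frac1{\pi/2-R}-\frac1{p+R}-\frac{2R}{(2\pi-p)^2-R^2}
\ \ge\ \frac1{\pi/2-R}-\frac1{2R}-\frac R{\pi^2}.
\]
The last expression increases with $R$ on $[\pi/2-1,\pi/2)$. At $R=\pi/2-1$ it
equals $\frac{\pi-3}{\pi-2}-\frac{\pi-2}{2\pi^2}>0.12-0.06>0$.
\end{proof}

We next define the function which fills the long gates. The functions $H$ and
$H_0$ together form one harmonic function near the half-line
$\{\pi+i\tau:\tau\ge-h\}$. Denoting it by $H$ as well, put
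\begin{equation}\label{eq:M}
v(\tau)=H(\pi+i\tau)-e^\tau+e^{-2h-\tau},\qquad
M(q)=v(\tau)+e^{-2h-\tau}\cos\sigma .
\end{equation}

\begin{lem}\label{lem:v}
On the line $\sigma=\pi$, the functions $M$ and $H+L$ have the same values and
the same gradient. On the line $\tau=-h$ we have $M=L$. Moreover,
\[
v'(\tau)>0,\qquad \tau>-h .
\]
\end{lem}

\begin{proof}
The values on $\sigma=\pi$ agree by definition, and both functions are
symmetric about that line. The second assertion holds because $v(-h)=0$.

The half-line is parametrized by $\pi+i\tau=Q_0(\pi+iy)$, $y\ge0$. With
$\rho=e^{-y}$, this means $e^\tau=F(-\rho)/\rho$. Consider the triangle with
vertices $0$, $1$ and $\rho e^{i\alpha}$. Let $\theta$ be its angle at $1$, and
let $\psi=\pi-\alpha-\theta$ be its angle at $\rho e^{i\alpha}$. For $0<\rho<1$
we have $0<\theta<\psi$, and
\[
\rho=\frac{\sin\theta}{\sin\psi},\qquad
|1-\rho e^{i\alpha}|=\frac{\sin\alpha}{\sin\psi},\qquad
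F(-\rho)=c_0e^{-2\kappa\theta}.
\]
Thus $e^\tau=c_0e^{-2\kappa\theta}/\rho$ and
$e^{-2h-\tau}=c_0\rho e^{-2\kappa\psi}$. By \eqref{eq:grad-Z},
\[
\partial_\tau H(\pi+i\tau)=-T_0(\pi+iy)=c_0|1-\rho e^{i\alpha}|^2/\rho .
\]
Therefore
\[
v'(\tau)=\frac{c_0\,A(\theta)}{\rho\sin^2\psi},\qquad
A(\theta)=\sin^2\alpha-e^{-2\kappa\theta}\sin^2\psi-e^{-2\kappa\psi}\sin^2\theta .
\]
We have $A(0)=0$. Since $\kappa=\cot\alpha$ and $d\psi/d\theta=-1$,
\[
A'(\theta)=\frac{2\sin\theta\sin\psi}{\sin\alpha}
\bigl(e^{-2\kappa\theta}-e^{-2\kappa\psi}\bigr),
\]
which is positive for $0<\theta<\psi$.
\end{proof}

\section{The flux term}\label{s:5}

We return to an arbitrary $n$ and a regular function $f$. Fix a gate $I=(l,r)$.
The function
\[
\Psi(q)=\left(\frac{\sinh\lambda(r-q)}{\sinh\lambda(q-l)}\right)^{1/2}
\]
is the square root of a real M\"obius transform of $e^{2\lambda q}$. It maps
$\Sigma$ conformally onto the first quadrant, and $I$ decreasingly onto
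$(0,\infty)$. By reflection, it maps
$\Sigma_I=\{|\tau|<h\}\setminus(\R\setminus I)$ onto the right half-plane. Hence
\[
\Gamma(q,s)=\frac1\pi\log\left|\frac{\Psi(s)+\Psi(q)}{\Psi(s)-\Psi(q)}\right|,
\qquad q\in\Sigma_I,\quad s\in I,
\]
is $1/\pi$ times the Green function of $\Sigma_I$. It is symmetric on
$I\times I$, and $\Gamma(\cdot,s)$ increases on $(l,s)$ and decreases on
$(s,r)$.

Extend $y=\im\omega_I$ to $\Sigma_I$ as an even function of $\tau$. The extension
is bounded and continuous, and it vanishes on $\partial\Sigma_I$. Its Laplacian
is $-2\mu$, where $d\mu=\partial_\tau y\,d\sigma$ is a finite measure on $I$
with positive density. The Riesz decomposition gives
\begin{equation}\label{eq:potential}
y(q)=\int_I\Gamma(q,s)\,d\mu(s),\qquad q\in\Sigma\cup I .
\end{equation}

\begin{prop}\label{prop:flux}
Suppose that $d_-=\sigma_--l$ and $d_+=r-\sigma_+$ lie in $[\pi/2,3\pi/2]$, and
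that $d=\sigma_+-\sigma_-\ge2\pi$. Then
\[
W_I(\tau):=\int_{\sigma_-}^{\sigma_+}\partial_\tau y(\sigma+i\tau)\,d\sigma
\]
is non-negative for $-h<\tau<0$ and positive for $\tau\ge0$.
\end{prop}

\begin{proof}
For $\tau\ge0$ the integrand is positive. Fix $\tau\in(-h,0)$ and put
$q_\pm=\sigma_\pm+i\tau$, so that $W_I(\tau)=x(q_+)-x(q_-)$. Taking harmonic
conjugates in \eqref{eq:potential}, we get
\[
x(q)=\text{const}-\frac1\pi\int_I\vartheta(q,s)\,d\mu(s),\qquad
\vartheta(q,s)=\arg\frac{\Psi(s)+\Psi(q)}{\Psi(s)-\Psi(q)}\in(0,\pi).
\]
Here
\[
2\cot\vartheta(q,s)=\frac{\Psi(s)}{\im\Psi(q)}-\frac1{\Psi(s)\,|\im(1/\Psi(q))|}.
\]
So it is enough to show that
\begin{equation}\label{eq:two-conditions}
\im\Psi(q_+)\le\im\Psi(q_-),\qquad
|\im(1/\Psi(q_-))|\le|\im(1/\Psi(q_+))| .
\end{equation}
Reflection in the perpendicular bisector of $I$ interchanges these two
inequalities, and it interchanges $d_-$ and $d_+$. We therefore prove only the
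first.

Put $m(s)=\arsinh\bigl(\sinh\lambda s/\sin\lambda|\tau|\bigr)$ for $s>0$. Then
$|\sinh\lambda(s\pm i\tau)|=\sin\lambda|\tau|\cosh m(s)$. From
$2(\im\Psi)^2=|\Psi^2|-\re\Psi^2$ we obtain, for $\sigma\in I$,
\[
2\bigl(\im\Psi(\sigma+i\tau)\bigr)^2
=\frac{\cosh\bigl(m(\sigma-l)-m(r-\sigma)\bigr)+\cosh\lambda(r-l)}
{\cosh^2m(\sigma-l)} .
\]
Write
\[
m_1=m(d_+),\quad m_2=m(d_-),\quad m_3=m(d_++d),\quad m_4=m(d_-+d).
\]
Both $m_3$ and $m_4$ exceed both $m_1$ and $m_2$. We must show that
\[
\frac{\cosh(m_4-m_1)+C}{\cosh^2m_4}\le\frac{\cosh(m_3-m_2)+C}{\cosh^2m_2}
\]
for $C=\cosh\lambda(r-l)\ge1$. Since $m_4>m_2$, it suffices to take $C=1$. The
inequality then becomes
\begin{equation}\label{eq:cosh}
\frac{\cosh\frac12(m_4-m_1)}{\cosh\frac12(m_3-m_2)}\le\frac{\cosh m_4}{\cosh m_2}.
\end{equation}

The function $m(s)$ is increasing and convex in $\log s$, because
$\xi\mapsto\log\sinh e^\xi$ and $\xi\mapsto\arsinh e^\xi$ are both increasing
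and convex. The hypotheses give
\[
\frac{d_+(d_++d)(d_-+d)}{d_-^3}\ge\frac13\cdot\frac53\cdot\frac73>1 .
\]
By Jensen's inequality, $m_1+m_3+m_4\ge3m_2$. In other words,
\[
\delta:=\tfrac12(m_4-m_1)-\tfrac12(m_3-m_2)\le m_4-m_2 .
\]
If $\delta\le0$, then \eqref{eq:cosh} is trivial. Otherwise we use the convexity
of $\log\cosh$ and the bound $\frac12(m_4-m_1)\le m_4$. They show that the
left-hand side of \eqref{eq:cosh} is at most
$\cosh m_4/\cosh(m_4-\delta)$, and this is at most $\cosh m_4/\cosh m_2$.
\end{proof}

\section{The endpoint term}\label{s:6}

We keep the gate $I=(l,r)$ of Section~\ref{s:5}. For continuous functions
$\phi$ and $g$ on $\overline I$, put
\[
\E(\phi,g)=\int_I\bigl(\phi\,\partial_\tau y+g\,y\bigr)\,d\sigma .
\]

\begin{prop}\label{prop:endpoint}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $I\subset[-\pi/2,\pi/2]$, then $\E(\varphi_{-1}+\varphi_0,\Theta)>0$.
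\item If $l<-R<r\le\pi/2$, then
$\E\bigl(\varphi_0,(\Theta-\Theta_{-1})\one_{(-R,\infty)}\bigr)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(\phi,g)$ be the pair in (i) or (ii). In (ii), $g$ is continuous because
$\Theta(-R)=\Theta_{-1}(-R)$. Define
\[
D(q)=\mathcal P(\phi\one_I)(q)+\int_I\Gamma(q,s)g(s)\,ds .
\]
By \eqref{eq:potential} and the symmetry of $\Gamma$,
\begin{equation}\label{eq:E-D}
\E(\phi,g)=\int_ID\,d\mu .
\end{equation}
The function $D$ is bounded and harmonic in $\Sigma$, and it vanishes on
$\partial\Sigma\setminus\overline I$. It is continuous up to $I$, and its limits
along $I$ at the two ends are $\phi(l)\ge0$ and $\phi(r)\ge0$. Near $I$, the
kernel $\Gamma(q,s)$ is $-\frac1\pi\log|q-s|$ plus a harmonic function which is
even in $\tau$. So the outer normal derivative of $D$ on $I$ is
\[
D_\tau=\partial_\tau\mathcal P(\phi\one_I)+g .
\]
The minimum principle and Hopf's lemma give two facts.
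\begin{enumerate}[label=(\alph*)]
\item If $D$ is negative somewhere on $I$, there is a point $q_0\in I$ with
$D(q_0)<0$ and $D_\tau(q_0)<0$.
\item If $D\ge0$ on $I$, then $D>0$ at every point of $I$ where $D_\tau>0$.
\end{enumerate}

In case (i), \eqref{eq:J} and Lemma~\ref{lem:S} give
\[
D_\tau=\Theta-\Theta_0-\Theta_{-1}+J*(\phi\one_{\R\setminus I})
\ge S(|\sigma|)>0,\qquad \sigma\in I .
\]
By (a) and (b), $D>0$ on $I$. This proves (i).

In case (ii), Lemma~\ref{lem:model}(ii) shows that $g>0$ on $(-R,R]$. If
$r\le R$, the assertion follows at once. Assume that $r>R$. Now
\begin{equation}\label{eq:D-tau}
D_\tau=g-\Theta_0+J*(\varphi_0\one_{[r,\infty)})\qquad\text{on }I,
\end{equation}
so $D_\tau\ge S>0$ on $[0,r)$. By (b) and \eqref{eq:E-D}, it is enough to prove
that $D\ge0$ on $I$.

Suppose not, and let $q_0$ be as in (a). Then $q_0<0$. We claim that
\begin{equation}\label{eq:small-mass}
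\int_l^{q_0}g<c_0 .
\end{equation}
If $q_0\le-R$, the integral is zero. Let $q_0>-R$. On $[-R,0]$ the function
$D_\tau=\Theta-\Theta_{-1}-J*(\varphi_0\one_I)$ is concave. It is positive at
$0$ and negative at $q_0$, so it is negative on $[-R,q_0]$. By
\eqref{eq:D-tau}, $g<\Theta_0$ there. Since $\Theta_0$ is increasing,
Lemma~\ref{lem:model}(iii) gives
\[
\int_l^{q_0}g\le\int_{-R}^0\Theta_0\le\frac12\int_{-R}^R\Theta_0<c_0 ,
\]
as claimed.

Let $(p,p')\subset I$ be an interval containing $q_0$. If $p'\le R$, then
$\int_p^{p'}g\ge0$ because $g\ge0$ on $(l,R]$. If $p'>R$, then
Lemma~\ref{lem:model}(iii) and \eqref{eq:small-mass} give
\[
\int_p^{p'}g\ge\int_{-R}^{p'}\Theta-\int_{-R}^\infty\Theta_{-1}-\int_l^{q_0}g
>3c_0-2c_0-c_0=0 .
\]
Every superlevel set of $\Gamma(q_0,\cdot)$ in $I$ is such an interval. Hence
\[
D(q_0)=\phi(q_0)+\int_I\Gamma(q_0,s)g(s)\,ds\ge0,
\]
which is a contradiction.
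\end{proof}

The proof uses only \eqref{eq:potential} and the positivity of the density of
$\mu$. So the translates of Proposition~\ref{prop:endpoint} by $2\pi\Z$, and
their mirror images, hold as well.

\section{Proof of Theorem \ref{thm:main}}\label{s:7}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be the regular extremal function of Proposition~\ref{prop:regular}. By
Proposition~\ref{prop:location}, for each gate $I=(l,r)$ there are integers $j$
and $k\ge0$ with
\[
|l-2\pi j|\le\frac\pi2,\qquad |r-2\pi(j+k)|\le\frac\pi2 .
\]
We call $k$ the \emph{order} of $I$. If $k\ge1$, put $\sigma_-=2\pi j+\pi$ and
$\sigma_+=2\pi(j+k)-\pi$, and call $[\sigma_-,\sigma_+]\subset I$ the
\emph{core} of $I$. If $k\ge2$, the hypotheses of Proposition~\ref{prop:flux}
hold. If $k\le1$, we put $W_I=0$.

We first construct the comparison function. On $\overline\HH$, let $V=M$ when
$\sigma$ lies in a core, and $V=H+L$ otherwise. On the strip attached along $I$,
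let $V_I=L$ if $k=0$, and
\[
V_I=\begin{cases}
H_j+L,&\sigma\le\sigma_-,\\
M,&\sigma_-\le\sigma\le\sigma_+,\\
H_{j+k-1}+L,&\sigma\ge\sigma_+,
\end{cases}
\]
if $k\ge1$. By Lemma~\ref{lem:v} these functions are $C^1$. Their Laplacian is
$v''(\tau)$ above and below the cores, and zero elsewhere. They are bounded and
have bounded gradients. The function $H+L$ is bounded, harmonic and periodic,
and it tends to $c_1$. Hence $V-c_1$ and its derivatives are $O(e^{-\tau})$ as
$\tau\to\infty$.

For real $x$, put $V^*(x)=V(Q(x))$ on the flats, and $V^*(x)=V_I(Q(x))$ on the
base belonging to $I$. The cores lie inside the gates, the functions
$\varphi_j$ are non-negative, and $M=L$ on $\tau=-h$. So $V^*\ge L\circ Q$, and
by \eqref{eq:coefficient},
\begin{equation}\label{eq:boundary-term}
\mathcal D:=\int_0^{2\pi n}(V^*-L\circ Q)\,dx
=\int_0^{2\pi n}V^*\,dx-2\pi n\,\widehat f(n)\ge0 .
\end{equation}

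Apply Green's formula to $y$ and $V$ on the cylinder $\HH/2\pi n\Z$, and to $y$
and $V_I$ on $\Sigma$. The estimates following Lemma~\ref{lem:surface} show that
the ends of the gates and the ends of the strips contribute nothing. As
$\tau\to\infty$, we have $y=\tau+O(1)$ and $\partial_\tau y\to1$. We obtain
\begin{align*}
\iint_{\HH/2\pi n\Z}y\,\Delta V
&=-2\pi n\,c_1+\int_0^{2\pi n}(V\partial_\tau y-y\,\partial_\tau V)\,d\sigma,\\
\iint_\Sigma y\,\Delta V_I
&=\int_I(y\,\partial_\tau V_I-V_I\,\partial_\tau y)\,d\sigma+\int_BV^*\,dx,
\end{align*}
where $B$ is the base belonging to $I$. In the first line, the part of the
integral outside the gates is the integral of $V^*$ over the flats.

Add these identities, summing over the gates modulo $2\pi n$. The function $y$
is smooth across each gate and vanishes on $\tau=-h$. So a gate with a core
contributes
\[
\int_{-h}^\infty v''(\tau)\int_{\sigma_-}^{\sigma_+}y\,d\sigma\,d\tau
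=-\int_{-h}^\infty v'(\tau)W_I(\tau)\,d\tau
\]
to the left-hand side. Using \eqref{eq:boundary-term}, we arrive at
\begin{equation}\label{eq:final}
2\pi n\bigl(c_1-\widehat f(n)\bigr)
=\mathcal D+\sum_I\int_{-h}^\infty v'W_I\,d\tau+\sum_I\E_I ,
\end{equation}
where $\E_I=\E(V-V_I,\ \partial_\tau V_I-\partial_\tau V)$.

By Lemma~\ref{lem:v} and Proposition~\ref{prop:flux}, the integral
$\int v'W_I$ is positive if $k\ge2$. It is zero otherwise. If $k=0$, then after a
translation $\E_I$ is the quantity in Proposition~\ref{prop:endpoint}(i), so it
is positive. If $k\ge1$, then $V$ and $V_I$ agree to first order on
$[2\pi j+R,\,2\pi(j+k)-R]$. Thus $\E_I$ is a sum of two terms, coming from the
parts of $I$ to the right and to the left of this interval. Translate so that
$j+k=0$. On the right part we have
\[
V-V_I=\varphi_0,\qquad \partial_\tau V_I-\partial_\tau V=\Theta-\Theta_{-1}.
\]
By Proposition~\ref{prop:endpoint}(ii), this part contributes a positive amount
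unless it is empty. By symmetry, the same is true of the left part.

Every term on the right of \eqref{eq:final} is therefore non-negative, and
$\widehat f(n)\le c_1$. Since $f$ is extremal, this proves \eqref{eq:main}, for
every $h>0$.

We turn to the equality cases. Since $\widehat f(n)\ge c_1$, every term in
\eqref{eq:final} vanishes. So every gate $I$ has order one and is contained in
the corresponding $G_j$. From $\mathcal D=0$ we see that $\varphi_j$ vanishes
off $I$, and hence $I=G_j$. Every $G_j$ occurs, by
Proposition~\ref{prop:location}. Thus $f$ and $F$ have the same gates. By
Lemma~\ref{lem:surface}, the branches of $Q_0^{-1}\circ Q$ fit together to give
a conformal automorphism of $\HH$. It commutes with $z\mapsto z+2\pi n$, so it
is a real translation. Therefore $t(f)=t_0$. By
Proposition~\ref{prop:regular}, every extremal function $g$ satisfies
$|g(0)|=c_0$.

Now let $g$ give equality in \eqref{eq:main}. After rotating the source and the
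target, we may assume that $\widehat g(n)=c_1$ and $g(0)>0$. Then $g$ is
extremal, so $g(0)=c_0$. Let $u,T$ belong to $g$, and let $u_0,T_0$ belong to
$F(\zeta^n)$. For $s>0$ we have $g^s\in\B_{sh}$. Writing $c_1=c_1(h)$, we get
\[
\re\widehat{g^s}(n)\le c_1(sh),
\]
with equality at $s=1$. By \eqref{eq:first-variation},
$\mean{Tu}=hc_1'(h)$. The same argument applied to $F(\zeta^n)$ gives
$\mean{T_0u_0}=hc_1'(h)$. The function $u_0$ has period $2\pi$, and the terms of
$T$ which have that period add up to $c_1+2c_0\cos x=T_0$. Hence
\[
\mean{Tu_0}=\mean{T_0u_0}=\mean{Tu}.
\]
The uniqueness in Lemma~\ref{lem:first-order} yields $u=u_0$, and so
$g(\zeta)=F(\zeta^n)$. Conversely, every function $\eta_1F(\eta_2\zeta^n)$ gives
equality.
\end{proof}

The corollary follows on multiplying by a function of $\zeta^n$. This device is
familiar from the punctured disk; compare \cite{HSZ77,MSUV15}, and see
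\cite{ILV26} for related consequences of the Krzy\.z inequality.

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
Put $\alpha'=\pi t/h\le\alpha$ and $h'=\pi\cot\alpha'\ge h$. Let $F_1$ be the
function \eqref{eq:F} for $h'$, and put $\delta=1-h/h'$. For $|\eta|=1$, the
function
\[
g(\zeta)=f(\zeta)\,F_1(\eta\zeta^n)^{\delta}
\]
maps $\D$ into $\A_{h'}$, and $|g(0)|=e^{-\alpha'\cot\alpha'}$. For a suitable
$\eta$,
\[
\left|\frac{\widehat g(n)}{g(0)}\right|
=\left|\frac{\widehat f(n)}{f(0)}\right|+2\delta\cos\alpha' .
\]
By Theorem~\ref{thm:main}, the left-hand side is at most $2\cos\alpha'$. Hence
\[
\left|\frac{\widehat f(n)}{f(0)}\right|\le\frac{2h}{h'}\cos\alpha'
=\frac{2h}\pi\sin\frac{\pi t}h .
\]
If equality holds, then $g$ is a function of $\zeta^n$, and so
$f(\zeta)=f_1(\zeta^n)$ with $f_1\colon\D\to\A_h$. For such $f$ the stated bound
is the Schwarz--Pick bound for $|f_1'(0)|$. It is attained exactly when $f_1$
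is a universal covering map.
\end{proof}

\end{document}
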